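\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title[Abelian fibrations and rational points]{Base changes of abelian fibrations and rational points on Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Potential density, Calabi--Yau threefolds, Abelian fibrations, Rational curves.}

\begin{abstract}
We prove that rational points are potentially dense on every Calabi--Yau threefold over a number field which is fibered in abelian surfaces, and more generally on every threefold of Kodaira dimension at most zero with such a fibration. Nothing is assumed about sections, singular fibers or the variation of the fibration. The main step is to move the branch points of a rational cover of the base until the pulled back fibration acquires a section whose multiples are Zariski dense.
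\end{abstract}

\maketitle

\section{Introduction}

Among the varieties defined over a number field, those of Kodaira dimension zero are expected to have a Zariski dense set of rational points after a finite extension of the field (see \cite{HaT}, \cite{Ca}). This property, called potential density, is known for abelian varieties. Bogomolov and Tschinkel proved it for every K3 surface with a pencil of curves of genus 1 (\cite{BT2}). In dimension three, the simply connected varieties with trivial canonical class and a pencil of abelian varieties are the Calabi--Yau threefolds fibered in abelian surfaces. The purpose of this paper is to prove potential density for all of them.

The standard way to produce rational points on a fibration in abelian varieties is to find a multisection with many rational points and to spread it by the group law. This method was developed in \cite{BT1}, \cite{BT2}, \cite{HaT} and \cite{HT}. Bogomolov, Halle, Pazuki and Tanimoto took up the problem for abelian fibered Calabi--Yau threefolds in \cite{BHPT}, and solved it for particular families coming from the constructions of \cite{HM} and \cite{GP}. As far as we know, the general case has remained open. The difficulty lies in finding the multisection. On a K3 surface one can use the rational curves which move with an ample class under deformation, whereas a threefold offers no comparable supply.

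Let $f:X\to\PP^1$ be an abelian fibration. Instead of looking for a curve in $X$, we look for a cover $\varphi:\PP^1\to\PP^1$ over which $f$ has a section. For suitable $\varphi$, the obstruction to a section lies in the quotient of a complex vector space by a finitely generated subgroup. When $K_X$ is trivial, the dimension of this vector space equals the number of branch points of $\varphi$ which are free to move. We show that moving them kills the obstruction. This is an instance of Green's density argument for Noether--Lefschetz loci (see \cite{CHM}), which Voisin used in \cite{Vo} to produce curves, with no control on the genus, on Calabi--Yau threefolds. We verify the required infinitesimal condition by means of Zucker's Hodge theory \cite{Zu}. The section we find is ramified over smooth fibers, and this forces its multiples to be dense, as for the saliently ramified multisections of \cite{BT1}.

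The cover has to be chosen with some care, because $f$ may have multiple fibers, may be isotrivial, and may acquire a constant factor after base change. In Theorem \ref{trichotomy} we show that there are three possibilities: $X$ is dominated by an abelian threefold; $X$ is dominated by the product of an elliptic K3 surface and an elliptic curve; or there is a cover to which the above argument applies. The third case is treated in Theorem \ref{curve}. Our main result is Theorem \ref{main}: \emph{rational points are potentially dense on every threefold of Kodaira dimension at most zero which is fibered in abelian surfaces}. As a consequence, a Calabi--Yau threefold with two genus 1 fibrations has potentially dense rational points, except possibly when both fibrations come from one pencil of K3 surfaces (Corollary \ref{two}). In Section \ref{examples} we illustrate the three cases.

\section{Definitions and notation}

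Varieties are defined over $\Qb\subset\C$, and we pass to $\C$ for analytic arguments.

\begin{definition}
Rational points are potentially dense on a variety $X$ if $X$ has a model over a number field $k$ for which $X(k)$ is Zariski dense.
\end{definition}

This property is birational and passes to the target of a dominant rational map.

\begin{definition}
A Calabi--Yau threefold is a smooth projective threefold with trivial canonical bundle and $h^1(\cO)=0$. A threefold is fibered in abelian surfaces if it admits a dominant rational map to a curve whose geometric generic fiber is birational to an abelian surface.
\end{definition}

\subsection{Non-degenerate subvarieties}

Let $f:X\to B$ be a morphism which, over a dense open set $U\subset B$, is a torsor under an abelian scheme $A$. The torsor is killed by an integer $N>0$. After shrinking $U$ we get a $U$-morphism
\[
\tau:f^{-1}(U)\to A,\qquad \tau(x+a)=\tau(x)+Na .
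\]

\begin{definition}
A point $x\in f^{-1}(U)$ is non-degenerate if the multiples of $\tau(x)$ are Zariski dense in the corresponding fiber of $A$. An irreducible subvariety meeting $f^{-1}(U)$ is non-degenerate if its generic point is.
\end{definition}

Abelian subvarieties specialize, so a subvariety containing a non-degenerate point is non-degenerate.

\begin{lemma}\label{spread}
Let $Z$ be a non-degenerate subvariety with potentially dense rational points. Then rational points are potentially dense on $f^{-1}(\overline{f(Z)}\cap U)$.
\end{lemma}

\begin{proof}
The maps $x\mapsto x+n\tau(x)$, $n\in\Z$, are all defined over one number field. The images of $Z$ under these maps are dense in $f^{-1}(\overline{f(Z)}\cap U)$.
\end{proof}

We shall use two known results. Every abelian variety over $\Qb$ has a point whose multiples are Zariski dense (\cite[Section 3]{HT}). Rational points are potentially dense on every K3 surface with a genus 1 fibration, with or without a section (\cite{BT2}).

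\subsection{N\'eron models}

Let $C$ be a smooth projective curve and let $A$ be an abelian surface over its function field, with good reduction outside a finite set $S$. We write $j:U=C\setminus S\to C$ for the inclusion and $\Omega$ for the canonical bundle of $C$. Let $\cA$ be the N\'eron model of $A$, let $\cA^0$ be its identity component, and let $L$ be its Lie algebra, a vector bundle of rank 2 on $C$. Let $V$ be the local system $H_1(A_t,\Z)$ on $U$. There is an exact sequence of sheaves of holomorphic sections
\begin{equation}\label{exp}
0\to j_*V\to L\xrightarrow{\ \exp\ }\cA^0\to 0 .
\end{equation}

Let $t$ be a local parameter at $v\in S$. The surface $A$ becomes semistable after extracting a root of $t$. Over any intermediate field, the Lie algebra of the N\'eron model consists of the invariants in that of the semistable model (\cite{Ed}). A basis of eigenvectors gives rational numbers $\alpha_1,\alpha_2\in[0,1)$, the \emph{exponents} at $v$, and a local basis $\ell_1,\ell_2$ of $L$ with the following property. After the base change $t=s^e$, the Lie algebra of the N\'eron model has the basis
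\begin{equation}\label{basis}
s^{-\lfloor e\alpha_1\rfloor}\ell_1,\qquad s^{-\lfloor e\alpha_2\rfloor}\ell_2,
\end{equation}
and the exponents become the fractional parts $\{e\alpha_1\},\{e\alpha_2\}$. In particular
\begin{equation}\label{height}
-\deg L=h+\sum_{v\in S}(\alpha_{v,1}+\alpha_{v,2}),
\end{equation}
where $h$ is the normalized degree of the Hodge bundle of a semistable model. One has $h\geq0$, with equality only if $A$ is isotrivial (\cite[Chapter V]{FC}).

\subsection{The Hodge structure on $H^1(C,j_*V)$}\label{hodge}

Let $(\cH,\nabla)$ be Deligne's extension of $V\otimes\cO_U$ whose residues have eigenvalues in $[0,1)$. Let $F\subset\cH$ be the Hodge subbundle, so that $L=\cH/F$. A polarization identifies $\cH^\vee$ with the extension whose residues have eigenvalues in $(-1,0]$, and identifies $F^\vee$ with $L$ over $U$.

The image sheaf $\nabla\cH\subset\cH\otimes\Omega(S)$ is coherent and contains $\cH^\vee\otimes\Omega$. We denote by $M$ its image in $L\otimes\Omega(S)$. Thus
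\begin{equation}\label{M}
M|_U=(L\otimes\Omega)|_U,\qquad F^\vee\otimes\Omega\subset M .
\end{equation}
The connection induces the Kodaira--Spencer map $\theta:F\to M$, which is symmetric for the polarization.

The complex $[\cH\to\nabla\cH]$ is a resolution of $j_*V_\C$. It is filtered by the subcomplexes
\[
\mathcal K^1=[F\to\nabla\cH]\ \supset\ \mathcal K^2=[0\to\nabla\cH\cap(F\otimes\Omega(S))],
\]
and the first two graded pieces are $L$ and $[\theta:F\to M]$. By Zucker's theorem (\cite[Sections 7 and 9]{Zu}), the spectral sequence of this filtration degenerates at $E_1$, and the subspaces $\Phi^p=\mathbb H^1(\mathcal K^p)$ form the Hodge filtration of a real Hodge structure of weight 2 on $H^1(C,j_*V_\C)$. We use three consequences.
\begin{itemize}
\item[(Z1)] If $V$ has no non-zero invariants, then $H^0(L)=0$ and $H^0(\ker\theta)=0$.
\item[(Z2)] $\Phi^1$ is the kernel of $H^1(j_*V_\C)\to H^1(L)$, and the natural map $\Phi^1/\Phi^2\to H^0(M/\theta F)$ is surjective.
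\item[(Z3)] The real classes in $\Phi^1$ span $\Phi^1/\Phi^2$ over $\C$.
\end{itemize}

\section{Singular fibers and adapted covers of the base}

In this section we attach a ramification index to each singular fiber, and we study the covers of the base which have these indices. The outcome is Theorem \ref{trichotomy}.

Here and in Section \ref{deform}, $X$ is a projective threefold with canonical singularities and $K_X\sim0$, and $\omega$ is a generator of its canonical sheaf. We are given a morphism $f:X\to B$ to a smooth curve whose generic fiber $T$ is a torsor under an abelian surface $A$. We fix a finite set $S\subset B$ outside which $f$ is a torsor under an abelian scheme and $\tau$ is defined. On a cover of $B$, the symbols $V,L,F,M,\theta$ refer to the pull back of $A$.

\subsection{The ramification index at a singular fiber}

Let $v\in S$, with local parameter $t$ and exponents $\alpha_1,\alpha_2$. After the base change $t=s^e$, let $\eta_e$ generate the invariant relative 2-forms on the N\'eron model. These forms can be read on $T$, and we define $a(e)\in\Z$ by
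\[
\omega=(\text{unit})\cdot s^{a(e)}\,\eta_e\wedge ds .
\]
Put $\gamma=a(1)+1-\alpha_1-\alpha_2$. By \eqref{basis},
\begin{equation}\label{ae}
a(e)=e\gamma-1+\{e\alpha_1\}+\{e\alpha_2\}.
\end{equation}
We say that $T$ is locally trivial at a point if it has a point over the fraction field of the henselian local ring.

\begin{definition}
An integer $e\geq1$ is admissible at $v$ if $a(e)=0$ and $T$ becomes locally trivial after the base change $t=s^e$.
\end{definition}

\begin{proposition}\label{ev}
One has $\gamma>0$, and there is a largest admissible integer $e_v$. It satisfies $\{e_v\alpha_i\}<1/2$ for $i=1,2$.
\end{proposition}

\begin{proof}
Suppose that $T$ is locally trivial after $t=s^e$. Then the N\'eron model is a smooth threefold with a dominant rational map to $X$. The pull back of $\omega$ is regular, so $a(e)\geq0$. Taking $e$ sufficiently divisible in \eqref{ae} gives $\gamma>0$. Hence admissible integers are at most $1/\gamma$.

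Let $e$ be the multiplicity of a component of $f^{-1}(v)$, and let $Y$ be the normalization of the base change of $X$ by $t=s^e$. At a general point above this component, $Y$ is \'etale over $X$ and smooth over the base. Smoothness shows that $T$ is locally trivial. By the N\'eron property, $\eta_e\wedge ds$ is regular at this point of $Y$, while $\omega$ does not vanish there. So $a(e)\leq0$, and $e$ is admissible.

Finally let $e$ be admissible, and let $n$ be the number of indices $i$ with $\{e\alpha_i\}\geq1/2$. Formula \eqref{ae} gives $a(2e)=1-n$. Since $a(2e)\geq0$, the integer $2e$ is admissible unless $n=0$.
\end{proof}

\subsection{Adapted covers}

\begin{definition}
A finite cover $\varphi:C\to B$ is adapted if it has ramification index $e_v$ at every point above $v$, for all $v\in S$. Its other ramification points are called free, and $b$ denotes their number, counted with multiplicity.
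\end{definition}

The pull back of $T$ to an adapted cover is locally trivial everywhere. Adapted covers exist: for each $v$, extract an $e_v$-th root of a function which has a simple zero at $v$ and is a unit at the other points of $S$. We put
\[
\chi=2-2g(B)-\sum_{v\in S}(1-1/e_v).
\]

\begin{lemma}\label{degree}
On an adapted cover $\varphi:C\to B$ one has
\[
-\deg L=b+2-2g(C)=\chi\deg\varphi .
\]
In particular $\chi\geq0$.
\end{lemma}

\begin{proof}
The form $\omega$ is a rational section of $\det L^\vee\otimes\Omega$ on $C$. Since $a(e_v)=0$, its divisor is the free part of the ramification divisor. This gives the first equality. The second is the Riemann--Hurwitz formula, and the sign of $\chi$ follows from \eqref{height}.
\end{proof}

Suppose that $\chi>0$. Then $B=\PP^1$ and at most three of the $e_v$ exceed 1. We construct covers $C_0\to C_1\to B$ by rational curves, with $C_0$ adapted.

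If there are three such indices, they form a spherical triple, and we take for $C_0=C_1$ the corresponding Galois cover. Otherwise we may assume that $e_v=1$ for $v\neq0,\infty$, where $e_v=1$ by convention if $v\notin S$. Let $d=\gcd(e_0,e_\infty)$. We define $C_1$ by $u^d=t$, and $C_0\to C_1$ by
\[
u=P^{e_0/d}/Q^{e_\infty/d},
\]
where $P,Q$ are general polynomials of degrees $e_\infty/d$ and $e_0/d$. The free ramification points are simple. Indeed, a multiple one can be split by a small deformation of the cover, and the deformed cover has the same form.

No non-trivial intermediate cover of $C_0\to C_1$ is branched only above $S$. Such a cover would be branched only at $0$ and $\infty$, so its degree would divide both $e_0/d$ and $e_\infty/d$. Hence $V$ has the same monodromy group on $C_0$ as on $C_1$.

\begin{theorem}\label{trichotomy}
One of the following holds.
\begin{enumerate}
\item $\chi=0$, and $X$ is dominated by an abelian threefold.
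\item $\chi>0$, the local system $V$ has non-zero invariants on $C_0$, and $X$ is dominated by the product of an elliptic curve and a K3 surface with a genus 1 fibration.
\item $\chi>0$, and $V$ has no non-zero invariants on $C_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\chi=0$, there is an adapted cover $C$ of genus 1 with $b=0$. On it $\deg L=0$. By \eqref{height}, $A$ is isotrivial and all its exponents vanish. So it has good reduction everywhere, and it becomes constant on an \'etale cover of $C$. Since $T$ is locally trivial, it comes from an \'etale $A[N]$-torsor, and it becomes trivial on a further \'etale cover. This gives (1).

Suppose now that $\chi>0$ and that $V$ has non-zero invariants on $C_0$, hence on $C_1$. By the theorem of the fixed part, $A$ contains a non-zero constant abelian subvariety $E_0$ over $C_1$. Since $\deg L<0$ on $C_0$, it is an elliptic curve. Let $E_1\subset A$ be a complementary elliptic curve.

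Let $d_v$ be the ramification index of $C_1$ above $v\in S$. It divides $e_v$. At a point of $C_1$ above $v$, the exponents are $0$ and the exponent $\beta$ of $E_1$. Thus $a(d_v)=d_v\gamma-1+\beta$. This is an integer, and $0<d_v\gamma\leq e_v\gamma\leq1$, so $a(d_v)=0$. As in Lemma \ref{degree}, it follows that $\deg L=-2$ on $C_1$. Moreover, if $d_v<e_v$, then $\beta=1-d_v\gamma>0$, and $E_1$ has additive reduction above $v$.

The quotient $T/E_1$ is a torsor under the constant curve $E'=A/E_1$. It comes from a character of the absolute Galois group of $\Qb(C_1)$ with values in $E'[N]$, and its local classes are the restrictions of this character to the inertia groups. They vanish except possibly at $0$ and $\infty$, where they are killed by the coprime integers $e_0/d$ and $e_\infty/d$. Hence the character is trivial. The fiber of $T$ over a point of $T/E_1$ is then an $E_1$-torsor $T_1\subset T$.

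We claim that $T_1$ is locally trivial everywhere. Let $K$ be the local field at a point of $C_1$. If this point lies above some $v$ with $d_v<e_v$, then $H^1(K,E_1)=0$, because the reduction is additive. At the other points $T$ is locally trivial. The map $E_0(K)\to E'(K)$ is surjective, so $H^1(K,E_1)\to H^1(K,A)$ is injective. This proves the claim.

The relatively minimal model $Y\to C_1$ of $T_1$ therefore has no multiple fibers, and $\chi(\cO_Y)=-\deg L=2$. So $Y$ is a K3 surface. Addition gives a dominant map $Y\times E_0\dashrightarrow X$.
\end{proof}

\section{Deformations of an adapted cover and rational curves on $X$}\label{deform}

The aim of this section is to construct a non-degenerate rational curve in case (3) of Theorem \ref{trichotomy}, which we assume throughout. We first remove a topological obstruction. We then move the free branch points and compute the derivative of the analytic obstruction. Finally we show that this derivative can be made invertible.

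\subsection{The topological obstruction}

On $C_0$ the torsor $T$ is locally trivial, so it defines a class in $H^1(C_0,\cA)$. This class lifts to $H^1(C_0,\cA^0)$, because $\cA/\cA^0$ has finite support. By \eqref{exp}, the obstruction to lifting it further to $H^1(C_0,L)$ lies in $H^2(C_0,j_*V)$. By Poincar\'e duality this is the group of coinvariants of $V$. It is finite, since $V_{\mathbb Q}$ is self-dual and has no invariants.

Let $m\geq2$ be a multiple of its order, and let $\psi:C=\PP^1\to C_0$ be a general map of degree $m$. The composite $\varphi:C\to B$ is adapted, and its free ramification points $c_1,\dots,c_b$ are simple. As $\psi$ is \'etale above $S$, the objects $\cA$, $L$, $F$ and $M\otimes\Omega^{-1}$ on $C$ are pulled back from $C_0$.

An intermediate cover of $\psi$ branched only above $S$ is \'etale over $C_0$, hence trivial. So $\psi$ does not change the monodromy group of $V$, and the trace map $H^2(C,j_*V)\to H^2(C_0,j_*V)$ is an isomorphism. Its composite with $\psi^*$ is multiplication by $m$. Therefore $\psi^*$ kills the obstruction, and on $C$ we have
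\begin{equation}\label{z}
[T]=\exp[z]\qquad\text{for some } [z]\in H^1(C,L).
\end{equation}

By (Z1), both summands of $L$ on $C_0$ have negative degree. Together with Lemma \ref{degree}, this gives on $C$
\begin{equation}\label{numbers}
H^0(L(1))=0,\qquad \deg L=-b-2,\qquad h^1(L)=b .
\end{equation}

\subsection{Moving the branch points}

Choose a local coordinate $t$ at each $\varphi(c_i)$, scaled so that the unit $t$-disc is small and disjoint from $S$. Then $\varphi$ is given by $t=s^2$ on disjoint discs $D_i=\{|s|<1\}$ around the $c_i$. Let $C^*$ be the complement of the closed discs $\{|s|\leq1/2\}$. For small $\eps=(\eps_1,\dots,\eps_b)$, glue to $C^*$ the discs
\[
D_{i,\eps}=\{(t,w):\ |t|<1,\ w^2=t-\eps_i\}
\]
by $t=s^2$ and $w=s\sqrt{1-\eps_i/s^2}$. We obtain a holomorphic family of adapted covers $\varphi_\eps:C_\eps\to B$ of genus 0, equal to $\varphi$ for $\eps=0$. We still call $c_i$ the point $w=0$.

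The bundles $L_\eps$ form a holomorphic family, and they satisfy \eqref{numbers} for $\eps$ in a small polydisc $\Delta$. So the spaces $H^1(L_\eps)$ form a vector bundle of rank $b$ on $\Delta$. For a vector $\xi$ in the fiber of $L_\eps$ at $c_i$, we write $\langle\xi\rangle\in H^1(L_\eps)$ for the class of the principal part $\xi/w$.

We use \v Cech covers of $C$ consisting of the $D_i$ and of small discs in $C^*$. All overlaps lie in $C^*$, so a cocycle on $C$ is also a cocycle on every $C_\eps$. In particular, a cocycle $u$ with values in $L$ or in $j_*V_\C$ defines a holomorphic section $\eps\mapsto[u]_\eps\in H^1(L_\eps)$. On $D_{i,\eps}$ we always use a frame of $L_\eps$ pulled back from the $t$-disc, and a prime denotes $d/dw$.

\begin{lemma}\label{derivative}
Suppose that $u_{\alpha\beta}=y_\beta-y_\alpha$ on $C_{\eps^0}$, for holomorphic sections $y_\alpha$ of $L_{\eps^0}$. Let $y_i$ be the section on $D_{i,\eps^0}$. Then
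\[
\frac{\partial[u]_\eps}{\partial\eps_i}\Big|_{\eps=\eps^0}=\pm\tfrac12\langle y_i'(0)\rangle .
\]
\end{lemma}

\begin{proof}
Write $y_i=p_i(t)+w\,q_i(t)$, with $p_i,q_i$ holomorphic on the $t$-disc. The same formula defines a section on $D_{i,\eps}$ for every $\eps$. After subtracting the resulting coboundary, $[u]_\eps$ is represented on the annuli $D_i\cap C^*$ by
\[
\pm\Big(\sqrt{t-\eps_i}-\sqrt{t-\eps_i^0}\,\Big)q_i(t).
\]
This vanishes at $\eps^0$, and its derivative there is $\mp q_i(t)/2w$. It remains to note that $q_i(\eps_i^0)=y_i'(0)$.
\end{proof}

\subsection{The infinitesimal condition}

For $\lambda\in\Phi^1$, choose a cocycle and write it as $\lambda_{\alpha\beta}=\nu_\beta-\nu_\alpha$ in $L$. Put
\[
\delta_i(\lambda)=\nu_i'(0)\in L_{c_i}.
\]
This is independent of the choices, because $H^0(L)=0$ and flat sections on $D_i$ are functions of $t=s^2$.

We need an elementary fact. Let $G$ be a rank 2 bundle on $C$, and choose a line in each fiber $G_{c_i}$. The \emph{modification} of $G$ along these lines is the subsheaf of sections whose values at the $c_i$ lie in them.

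\begin{lemma}\label{modify}
Suppose that both summands of $G$ have degree at least $r$, and that $\deg G\geq2r+b$. For a general choice of the lines, both summands of the modification have degree at least $r$.
\end{lemma}

\begin{proof}
If $n\leq n'$, a general modification at one point changes $\cO(n)\oplus\cO(n')$ into $\cO(n)\oplus\cO(n'-1)$. Before each of the $b$ steps the degree is at least $2r+1$, so $n'\geq r+1$. The conclusion is an open condition on the lines.
\end{proof}

\begin{proposition}\label{green}
There is a real class $\lambda\in\Phi^1$ such that the $\langle\delta_i(\lambda)\rangle$ form a basis of $H^1(L)$.
\end{proposition}

\begin{proof}
By Serre duality, classes $\langle\xi_1\rangle,\dots,\langle\xi_b\rangle$ span $H^1(L)$ if and only if no non-zero section of $L^\vee\otimes\Omega$ annihilates every $\xi_i$. This bundle has degree $b-2$. By \eqref{numbers} and Lemma \ref{modify} with $r=-1$, its general modification is $\cO(-1)^2$. Hence the $\langle\xi_i\rangle$ form a basis whenever the $\xi_i$ are non-zero and their directions lie in a certain dense open set $O\subset\prod_i\PP(L_{c_i})$.

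Since $dt=2s\,ds$, the map $\theta$ vanishes at every $c_i$. A section of $M/\theta F$ therefore has a value in $M_{c_i}=L_{c_i}\,ds$. We claim that $\delta_i(\lambda)\,ds$ is the value of the image of $\lambda$ in $H^0(M/\theta F)$. To see this, represent $\lambda$ by a hypercocycle of $\mathcal K^1$. This consists of sections $\sigma_{\alpha\beta}$ of $F$ and $\nabla h_\alpha$ of $\nabla\cH$, with $\nabla(h_\beta-h_\alpha)=\nabla\sigma_{\alpha\beta}$. Then $\lambda_{\alpha\beta}=h_\beta-h_\alpha-\sigma_{\alpha\beta}$, so $\nu_\alpha$ is $h_\alpha$ modulo $F$. The image of $\lambda$ in $H^0(M/\theta F)$ is given by the $\nabla h_\alpha$. In a frame pulled back from the $t$-disc, the connection matrix vanishes at $c_i$, and the claim follows.

The determinant of the $\langle\delta_i(\lambda)\rangle$ is thus a polynomial on $\Phi^1/\Phi^2$. By (Z3), if it is not identically zero, it is non-zero on some real class. By (Z2), it suffices to find a section of $M/\theta F$ whose values at the $c_i$ are non-zero and have directions in $O$. We distinguish three cases, according to the generic rank of $\theta$.

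\emph{Rank 2.} The sheaf $M/\theta F$ has finite support, so the values at the $c_i$ can be prescribed arbitrarily.

\emph{Rank 1.} Let $I\subset M$ be the saturation of $\theta F$. Then $M/I=\psi^*R\otimes\Omega$ for a line bundle $R$ on $C_0$. By \eqref{M}, $R^\vee$ is a subsheaf of $F$ on $C_0$. It annihilates the image of $\theta$, so by symmetry it lies in $\ker\theta$. By (Z1) we get $\deg R\geq1$, and hence $\deg M/I\geq m-2\geq0$.

Choose a section of $M/I$ which vanishes at no $c_i$, and lift it to $M/\theta F$. The sheaf $I/\theta F$ has finite support and surjects onto each line $I_{c_i}$. By adding sections of it, we obtain at each $c_i$, independently, every direction other than $I_{c_i}$. So we can reach $O$.

\emph{Rank 0.} The monodromy is finite, and $\nabla$ induces logarithmic connections on $F$ and $L$. To each non-zero residue $\alpha$ of $L$ corresponds the residue $1-\alpha$ of $F$. On $C_0$ the residue theorem gives
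\[
-\deg L=\sum\alpha,\qquad \deg F^\vee=\sum(1-\alpha),
\]
with sums over all non-zero exponents. There is at least one of these, since $\deg L<0$. All of them are less than $1/2$, by Proposition \ref{ev}. Hence $\deg F^\vee\geq-\deg L+1$ on $C_0$. Pulling back to $C$, we find
\[
\deg(F^\vee\otimes\Omega)\geq(b+2)+m-4\geq b .
\]
By (Z1), $H^0(F)=0$ on $C_0$. So both summands of $F^\vee\otimes\Omega$ on $C$ have degree at least $m-2\geq0$. By Lemma \ref{modify}, the modification of $F^\vee\otimes\Omega$ along a general element of $O$ is globally generated. A general section of this modification is a section of $M$ with the required values.
\end{proof}

\subsection{The rational curve}

Let $r:C_\eps\to X$ be a morphism with $f\circ r=\varphi_\eps$. The tangent vector $r'(c_i)$ is vertical, so it belongs to the fiber of $L_\eps$ at $c_i$.

\begin{lemma}\label{salient}
If the classes $\langle r'(c_i)\rangle$ span $H^1(L_\eps)$, then the image of $r$ is non-degenerate.
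\end{lemma}

\begin{proof}
Otherwise there are an integer $n>0$ and a proper abelian subvariety $A'\subset A$ over $\C(C_\eps)$ which contains $n\,\tau\circ r$. Near $c_i$, the subvariety $A'$ is given by a sublattice of $V$, so it is pulled back from the $t$-disc. The derivative of $n\,\tau\circ r$ at $c_i$ is $nN\,r'(c_i)$. Hence every $r'(c_i)$ lies in the Lie algebra $L'$ of the N\'eron model of $A'$.

By Poincar\'e reducibility, $L_\eps=L'\oplus L''$ with $L''\neq0$. By \eqref{numbers}, $H^1(L'')\neq0$. The classes $\langle r'(c_i)\rangle$ all lie in $H^1(L')$, so they do not span.
\end{proof}

\begin{theorem}\label{curve}
In case (3) of Theorem \ref{trichotomy}, $X$ contains a non-degenerate rational curve which dominates $B$ and is defined over $\Qb$.
\end{theorem}

\begin{proof}
By \eqref{z}, there are local sections $x_\alpha$ of $T$ and a cocycle $z$ of $L$ with $x_\beta-x_\alpha=\exp z_{\alpha\beta}$. Two sections on $D_i$ differ by an exponential. After changing $z$ by a coboundary, we may therefore assume that the section $x_i$ on $D_i$ is pulled back from the $t$-disc. The same sections and the same cocycle then describe $T$ on every $C_\eps$.

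Let $\lambda$ be the class given by Proposition \ref{green}. Choose $\lambda_n\in H^1(C,j_*V)$ such that $\lambda_n/n$ tends to $\lambda$. Trivialize the bundle $H^1(L_\eps)$ and consider the holomorphic maps $\Delta\to\C^b$ given by
\[
G(\eps)=[\lambda]_\eps,\qquad G_n(\eps)=\tfrac1n[z+\lambda_n]_\eps .
\]
The $G_n$ converge to $G$ uniformly on compact sets. We have $G(0)=0$, and $dG(0)$ is invertible by Lemma \ref{derivative}. So for large $n$ the map $G_n$ has a zero $\eps$ at which $dG_n$ is invertible.

On this curve $C_\eps$, write $(z+\lambda_n)_{\alpha\beta}=y_\beta-y_\alpha$. Since $\exp\lambda_n=0$, the sections $x_\alpha-\exp y_\alpha$ glue. Above $S$ they are translates of local points of $T$ by holomorphic sections of the N\'eron model, so they are meromorphic. They therefore define a morphism $r:C_\eps\to X$ with $f\circ r=\varphi_\eps$. As $x_i$ is a function of $t$, we have $r'(c_i)=-y_i'(0)$. By Lemma \ref{derivative}, the invertibility of $dG_n(\eps)$ says that the $\langle r'(c_i)\rangle$ form a basis of $H^1(L_\eps)$.

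It remains to descend to $\Qb$. Consider the maps $\PP^1\to X$ of the same degree as $r$ whose composite with $f$ is adapted and has simple free ramification. They form a scheme of finite type over $\Qb$, whose $\Qb$-points are dense in its complex points for the classical topology. For such a map close to $r$, the composite with $f$ is isomorphic to $\varphi_{\tilde\eps}$ with $\tilde\eps$ close to $\eps$. The hypothesis of Lemma \ref{salient} still holds for it, by continuity. A $\Qb$-point close to $r$ gives the required curve.
\end{proof}

\section{Rational points on fibered threefolds}

We now deduce the main theorem, and we apply it to threefolds with two genus 1 fibrations.

\begin{theorem}\label{main}
Let $X$ be a smooth projective threefold over $\Qb$ which is fibered in abelian surfaces and has Kodaira dimension at most 0. Then rational points are potentially dense on $X$. In particular, this holds for every Calabi--Yau threefold fibered in abelian surfaces.
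\end{theorem}

\begin{proof}
We resolve the fibration and run the minimal model program over the base (see \cite{KM}). We may thus assume that $X$ has terminal singularities, that $f:X\to B$ is a morphism whose generic fiber is a torsor under an abelian surface, and that $K_X$ is $f$-nef. Since $K_X$ is trivial on the generic fiber, Zariski's lemma gives $K_X\sim_{\mathbb Q}f^*D$ for a $\mathbb Q$-divisor $D$ on $B$.

Suppose that the Kodaira dimension is 0. Then $D$ is torsion. The index one cover of $X$ is \'etale over the smooth locus, and it has terminal singularities and trivial canonical class. After Stein factorization it is again fibered in abelian surfaces. We may replace $X$ by this cover and apply Theorem \ref{trichotomy}. In cases (1) and (2), $X$ is dominated by a variety with potentially dense rational points. In case (3) we conclude by Theorem \ref{curve} and Lemma \ref{spread}.

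Suppose that the Kodaira dimension is $-\infty$. Then the threefold $X$ is uniruled (see \cite{KM}), so there is a rational curve through each of its $\Qb$-points. Choose a non-degenerate $\Qb$-point on a smooth fiber. This fiber contains no rational curves, so a rational curve through the point dominates $B$. We conclude again by Lemma \ref{spread}.
\end{proof}

\begin{rem}{\rm
The bound on the Kodaira dimension cannot be dropped. The product of an abelian surface and a curve of genus 2 has Kodaira dimension 1, and it fails potential density by Faltings' theorem. In case (3) the proof gives more than is stated: $X$ contains a Zariski dense union of rational curves, all defined and parametrized over one number field.}
\end{rem}

\begin{corollary}\label{two}
Let $X$ be a Calabi--Yau threefold over $\Qb$ with two distinct genus 1 fibrations $\pi_i:X\to B_i$, $i=1,2$. Then either rational points are potentially dense on $X$, or there is a rational map from $X$ to a curve which factors through both $\pi_1$ and $\pi_2$ and whose general fiber is birational to a K3 surface.
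\end{corollary}

\begin{proof}
For general $x\in X$, let $E_x$ be the fiber of $\pi_2$ through $x$. Let $Y_x$ be the irreducible surface swept out by the fibers of $\pi_1$ through the general points of $E_x$.

Suppose that $Y_x$ dominates $B_2$ for general $x$. For an abelian scheme over a variety over $\Qb$, specialization is injective on a given finitely generated group of sections at a dense set of closed points (\cite{Ma}). We apply this over an open set of $X$, to the product of the two Jacobians and the sections $(\tau_1,0)$ and $(0,\tau_2)$. We obtain a general point $x\in X(\Qb)$ which is non-degenerate for both fibrations. Lemma \ref{spread}, applied to $E_x$ and $\pi_1$, gives potential density on $Y_x$. Applied to $Y_x$ and $\pi_2$, it gives potential density on $X$.

Otherwise $Y_x$ is swept out by fibers of both fibrations, and $Y_y=Y_x$ for general $y\in Y_x$. These surfaces are then the fibers of a rational map to a curve, which factors through $\pi_1$ and $\pi_2$. A resolution of the general one has a non-zero holomorphic 2-form, by adjunction. It also has two genus 1 fibrations, so its Kodaira dimension is 0. Hence it is birational to a K3 surface or to an abelian surface. In the latter case Theorem \ref{main} applies.
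\end{proof}

\section{Examples}\label{examples}

We describe the indices $e_v$ for some familiar threefolds. Case (1) of Theorem \ref{trichotomy} occurs for the product of an abelian surface and an elliptic curve. The examples below show that the other two cases occur for Calabi--Yau threefolds.

\subsection{A threefold in case (2)}

Let $Y$ be the K3 surface obtained from a general rational elliptic surface by a quadratic base change branched at two smooth fibers. Let $\iota$ be the covering involution, let $E$ be an elliptic curve, and let $X$ be the crepant resolution of $(Y\times E)/(\iota,-1)$. It is fibered in abelian surfaces over the base of the rational elliptic surface.

At the two branch points the exponents are $0$ and $1/2$, and $\gamma=1/2$. Both 1 and 2 are admissible there, so $e_v=2$. At the other singular fibers $e_v=1$. Thus $\chi=1$, the curve $C_0$ is the base of $Y$, and Theorem \ref{trichotomy} recovers the map $Y\times E\dashrightarrow X$.

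\subsection{Threefolds in case (3)}

Let $X$ be the fiber product of two general rational elliptic surfaces (\cite{Sc}). All the $e_v$ equal 1, the map $\theta$ has rank 2, and one can take $m=2$. Then $b=2$. Theorem \ref{curve} finds a position of the two branch points for which both quadratic twists acquire a section of infinite order.

If instead the two surfaces are $y^2=x^3+g_i(t)$, with $g_1,g_2$ coprime squarefree sextics, then $\theta=0$. The exponents at each of the twelve singular fibers are $0$ and $1/6$, and the last case of Proposition \ref{green} is the relevant one.

Finally, suppose that the generic fiber is geometrically simple and not isotrivial, as for the Horrocks--Mumford quintics (\cite{HM}, \cite{GP}). The proof of Theorem \ref{trichotomy} shows that case (3) holds. So every such Calabi--Yau threefold has a Zariski dense union of rational curves over one number field, whether or not its fibration has a section.

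\begin{thebibliography}{BHPT}

\bibitem[BHPT]{BHPT} F. Bogomolov, L. H. Halle, F. Pazuki, S. Tanimoto, \emph{Abelian Calabi--Yau threefolds: N\'eron models and rational points}, Math. Res. Lett. 25 (2018).

\bibitem[BT1]{BT1} F. Bogomolov, Yu. Tschinkel, \emph{On the density of rational points on elliptic fibrations}, J. Reine Angew. Math. 511 (1999).

\bibitem[BT2]{BT2} F. Bogomolov, Yu. Tschinkel, \emph{Density of rational points on elliptic K3 surfaces}, Asian J. Math. 4 (2000).

\bibitem[Ca]{Ca} F. Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).

\bibitem[CHM]{CHM} C. Ciliberto, J. Harris, R. Miranda, \emph{General components of the Noether--Lefschetz locus and their density in the space of all surfaces}, Math. Ann. 282 (1988).

\bibitem[Ed]{Ed} B. Edixhoven, \emph{N\'eron models and tame ramification}, Compositio Math. 81 (1992).

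\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[GP]{GP} M. Gross, S. Popescu, \emph{Calabi--Yau threefolds and moduli of abelian surfaces I}, Compositio Math. 127 (2001).

\bibitem[HaT]{HaT} J. Harris, Yu. Tschinkel, \emph{Rational points on quartics}, Duke Math. J. 104 (2000).

\bibitem[HT]{HT} B. Hassett, Yu. Tschinkel, \emph{Abelian fibrations and rational points on symmetric products}, Internat. J. Math. 11 (2000).

\bibitem[HM]{HM} G. Horrocks, D. Mumford, \emph{A rank 2 vector bundle on $\PP^4$ with 15,000 symmetries}, Topology 12 (1973).

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Ma]{Ma} D. Masser, \emph{Specializations of finitely generated subgroups of abelian varieties}, Trans. Amer. Math. Soc. 311 (1989).

\bibitem[Sc]{Sc} C. Schoen, \emph{On fiber products of rational elliptic surfaces with section}, Math. Z. 197 (1988).

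\bibitem[Vo]{Vo} C. Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, in: Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. 45 (2006).

\bibitem[Zu]{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).

\end{thebibliography}

\end{document}
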